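\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The Linear Coding Capacity of a Network\\ over a Finite Field Is Uncomputable}
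\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that no algorithm computes the linear coding capacity of a network over a finite field, or even approximates it within any constant factor. This holds for each fixed finite field, and also when the code designer may choose the field. Consequently, no recursively enumerable family of linear rank inequalities over a finite field implies all of the others. The proof compresses systems of matrix equations in the rank metric, and a characteristic-dependent linear rank inequality keeps the loss in this compression bounded.
\end{abstract}

\section{Introduction}

The linear coding capacity of a network is the supremum of the rates of its linear solutions, over all block lengths. A search through all codes gives lower bounds that converge to it. Upper bounds come from linear rank inequalities, which may depend on the characteristic of the field. If enough such inequalities could be generated mechanically, then the two sequences of bounds would meet, and the capacity could be computed to any accuracy.

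Dougherty, Freiling, and Zeger~\cite{DFZ} constructed characteristic-dependent inequalities in order to obtain such upper bounds, and pointed out that the existence of an algorithm for the linear capacity was unknown. We prove that there is none.

Specifically, for each prime $p$, we turn any Turing machine into a network and a threshold. If the machine runs forever, then the linear capacity is at most the threshold over every finite field. If it halts, then the linear capacity in characteristic $p$ exceeds the threshold by any prescribed factor (Theorem~\ref{thm:main}). Thus the linear capacity cannot be approximated within any constant factor (Corollary~\ref{cor:capacity}), and every mechanical method for generating linear rank inequalities over a finite field is incomplete, even in the limit (Corollary~\ref{cor:cone}). Nonlinear codes are not treated here.

\subsection{Background}

Network coding originates with Ahlswede, Cai, Li, and Yeung~\cite{ACLY}. Linear codes do not always achieve capacity, and their performance depends on the characteristic~\cite{insufficient,BKL,DFZ}.

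Several \emph{exact} questions are now known to be undecidable. K\"uhne and Yashfe~\cite{KY1,KY2} proved this for multilinear and almost multilinear representability of matroids, and Li~\cite{Li} proved it for solvability of networks. Recent preprints do the same for unconditional information inequalities and linear rank inequalities~\cite{Bag,Chen}. These are the closest earlier results. They concern whether a quantity lies exactly on a boundary, so they do not exclude an algorithm that computes the quantity to any requested accuracy. Chen~\cite{Chen} records the corresponding approximation problem for the entropy cone as open. Groups with no approximations in the rank metric have also been found, in positive characteristic through the failure of direct finiteness~\cite{OAI,BLMM}, and over the complex numbers by Bachner~\cite{Bachner}.

Uncomputability with a gap is known for entangled games, by Ji, Natarajan, Vidick, Wright, and Yuen~\cite{MIP}, and for permutations, by Bowen, Chapman, Lubotzky, and Vidick~\cite{AL}. We borrow their strategy of recursive compression, in a form close to that of Marks, Nezhadi, and Yuen~\cite{MNY}. Their soundness proofs use Hilbert space geometry, which a finite field lacks, and we use none of their theorems. Other sources are credited where they are used.

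\subsection{Linear Rank Inequalities and Network Coding}

The \emph{rank vector} of subspaces $B_1,\dots,B_s$ of a finite-dimensional vector space over $\F$ lists the dimensions of the spans of all subcollections. A \emph{linear rank inequality} over $\F$ is a homogeneous linear inequality satisfied by all such vectors.

We use the network model of~\cite{DFZ}. In a $(k,n)$ \emph{linear solution} of a directed acyclic network, the messages lie in $\F^k$, each edge carries a vector in $\F^n$ that depends linearly on the inputs to its tail, and each demand node recovers its message. The \emph{linear capacity} over $\F$ is the supremum of $k/n$. For finite fields it depends only on the characteristic, by extension and restriction of scalars.

\subsection{Systems of Matrix Equations}

\begin{defn}
A \emph{system} $\cS$ is a finite list of variables and of relations of the forms $x=1$, $x+y=z$, and $xy=z$. An \emph{assignment} replaces the variables by endomorphisms of a nonzero finite-dimensional space $M$ over $\F$. Its \emph{error} is the largest rank of the difference of the two sides of a relation, divided by $\dim M$. The infimum of the errors is $\val_\F(\cS)$.
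\end{defn}

Fix a prime $p$. All spaces are over $\F_p$ unless stated otherwise, and $\val=\val_{\F_p}$. This equals $\val_\F$ for every finite $\F$ of characteristic $p$. Any polynomial relation can be included in a system by naming its subexpressions, and invertibility can be imposed by naming an inverse. For relations of bounded length, this changes errors by a bounded factor.

The proof has the following plan. Section~\ref{sec:amplify} associates to $\cS$ a large finite algebra, whose approximate representations with error $\eps$ yield assignments for $\cS$ with much smaller error. Section~\ref{sec:compress} stores such a representation as one block diagonal matrix, with blocks indexed by a register. It is easy to describe the register by a short system, but doing so multiplies errors by an unbounded factor, which would cancel the gain. Sections~\ref{sec:rigid} and~\ref{sec:test} reduce that factor to a constant. Section~\ref{sec:networks} applies the resulting compression recursively and passes to networks.

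\section{Preliminaries}

In this section, we fix conventions and prove five lemmas of linear algebra.

Dimensions and ranks are divided by the dimension of the ambient space $M$, or by that of $M^n=\F^n\otimes M$ when we work there. Constants in $O(\cdot)$ may depend on $p$ and on fixed groups and lists of relations. They never depend on $\dim M$ or on the parameters $q,N,t,d$ introduced later. We write
\[
X\approx_\delta X'\ \text{ if }\ \rk(X-X')=O(\delta),\qquad
A\subseteq_\delta B\ \text{ if }\ \dim A/(A\cap B)=O(\delta).
\]
A subspace $A$ is \emph{$\delta$-invariant} under $X$ if $\dim(A+XA)/A\le\delta$. Families $(X_i)$ on $M$ and $(X_i')$ on $M'$ are \emph{$\delta$-close} if there is a linear map $j:M\to M'$ whose kernel and cokernel have dimension at most $\delta$ and for which $\rk(jX_i-X_i'j)\le\delta$ for all $i$.

Sums and intersections of two $\delta$-invariant subspaces are $2\delta$-invariant. If $K$ and $Y$ are $\delta$-invariant, then the matrices induce matrices on $Y/(Y\cap K)$, well defined up to rank $O(\delta)$. Passing to these, or transporting matrices along a map $j$ as above, adds $O(\delta)$ to the error of any relation of bounded length.

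The metric $\dist(A,B)=\dim(A+B)-\dim(A\cap B)$ satisfies
\begin{equation}\label{eq:uncross}
\dist(E\cap E',D)+\dist(E+E',D')\le\dist(E,D)+\dist(E',D')
\quad\text{for } D\subseteq D'.
\end{equation}
The symbol $\Ex$ denotes an average, uniform unless stated otherwise.

\begin{lem}\label{lem:center}
Let a finite group act linearly or projectively on $M$, and suppose $\Ex_g\dim(A+gA)/A\le\delta$. Then $A$ is within $2\delta$ of an invariant subspace. Also, if $X$ is a linear map between semisimple representations and $\Ex_g\rk(gX-Xg)\le\delta$, then $X$ is within rank $O(\delta)$ of an intertwiner. The constant is absolute.
\end{lem}

\begin{proof}
By~\eqref{eq:uncross}, the minimizers of $\Ex_g\dist(\cdot,gA)$ are closed under sums. The largest one, $A'$, is invariant, and
$\dist(A',A)=\Ex_g\dist(A',gA)\le\Ex_g\dist(A,gA)\le2\delta$.

Apply this to the graph of $X$. In the resulting invariant subspace, take an invariant complement to its intersection with the target space. This is the graph of an intertwiner on a subrepresentation of codimension $O(\delta)$. Extend it by zero on an invariant complement.
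\end{proof}

The next lemma is a rank analogue of a theorem of Gowers and Hatami~\cite{GH}. Stability questions of this kind were raised by Kazhdan and Ziegler~\cite{KZ}.

\begin{lem}\label{lem:stable}
Let $G$ be a finite group whose irreducible representations over $\F$ are one-dimensional, and let $c$ be a $2$-cocycle with values in $\F^*$. Suppose $f:G\to GL(M)$ satisfies
\[
\Ex_{g,h}\rk\bigl(f(g)f(h)-c(g,h)f(gh)\bigr)\le\delta .
\]
Then there are a representation $\rho$ with multiplier $c$, and a map $j$ from $M$ to its space, such that the kernel and cokernel of $j$ and $\Ex_g\rk(jf(g)-\rho(g)j)$ are all $O(\delta)$, with absolute constants. If the hypothesis holds for every $g,h$, then the conclusion holds for every $g$.
\end{lem}

\begin{proof}
Work in $\F[G]\otimes M$, and define
\[
\sigma(g)(h\otimes v)=gh\otimes f(g)v,\qquad
\rho(g)(h\otimes v)=gh\otimes c(g,h)f(gh)f(h)^{-1}v .
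\]
Then $\rho$ is an exact representation with multiplier $c$, and $Z_g=\ker(\rho(g)-\sigma(g))$ has average codimension at most $\delta$. A composition series of $\F[G]$ gives a $\sigma$-invariant flag $(D_i)$. On $D_i/D_{i-1}\cong M$, the map $\sigma(g)$ acts as $\chi_i(g)f(g)$ for a character $\chi_i$. Let $E_i$ be the largest $\rho$-invariant subspace at minimum distance from $D_i$. By~\eqref{eq:uncross}, these exist and form a flag. Put $H_i=E_i/E_{i-1}$, and let $A_i\subseteq B_i\subseteq H_i$ be the images of $E_i\cap D_{i-1}$ and $E_i\cap D_i$.

Choose a basis adapted to both flags. Let $S^<$, $S^=$, and $S^\le$ be spanned by the basis vectors whose $D$-level is less than, equal to, and at most their $E$-level. The $E$-leading terms of $S^<\cap Z_g$ span a graded subspace of $\bigoplus A_i$ of codimension at most $\codim Z_g$. A vector of $S^<\cap Z_g$ of $E$-level $i$ lies in $E_i\cap D_{i-1}$, and so does its common image under $\rho(g)$ and $\sigma(g)$. Hence
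\[
\sum_i\dim(A_i+\rho(g)A_i)/A_i\le\codim Z_g .
\]
The same holds for the $B_i$, using $S^\le$. By Lemma~\ref{lem:center}, there are invariant $A_i',B_i'\subseteq H_i$ whose distances from $A_i,B_i$ sum, over all $i$, to at most $4\delta$.

Comparing $E_{i-1}$ with the preimage of $A_i'$ gives $\dim A_i'\ge2\dim(A_i'\cap A_i)$, that is, $\dist(A_i',A_i)\ge\dim A_i$. Comparing $E_i$ with the preimage of $B_i'$ gives $\dist(B_i',B_i)\ge\dim H_i/B_i$. Therefore $\codim S^=\le4\delta$.

Let $j_i:D_i/D_{i-1}\to H_i$ fix the basis vectors in $S^=$ and kill the others. On leading terms of $S^=\cap Z_g$, the maps $j_i\sigma(g)$ and $\rho(g)j_i$ agree modulo $A_i$. So the kernels, cokernels, and average intertwining errors of the $j_i$ sum to $O(\delta)$. Choose an $i$ no worse than average, and twist $H_i$ by $\chi_i^{-1}$. For the last assertion, write $g=(gh)h^{-1}$ with $h$ random.
\end{proof}

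\begin{lem}\label{lem:character}
Let $M$ be a space over $\F_q$, let $m=q-1$, and let $c\in\F_q^*$. If $f:\Z/m\to GL(M)$ satisfies $f(a+b)\approx_\delta f(a)f(b)$ and $f(a+1)\approx_\delta cf(a)$ on average, then $f(a)\approx_\delta c^a$ on average.
\end{lem}

\begin{proof}
The representation from Lemma~\ref{lem:stable} has $\rho(1)\approx_\delta c$, and $\rho(a)=c^a$ on the kernel of $\rho(1)-c$.
\end{proof}

\begin{lem}\label{lem:select}
Let $X_0=1,X_1,\dots,X_s$ act on $M$, and let $K_1,K_2\subseteq M$. Suppose that $K_1^n\subseteq_\delta gK_2^n$, uniformly over all $n$ and all invertible $g=\sum C_i\otimes X_i$, where the $C_i$ are $n\times n$ matrices. Then there is a subspace $K$ with $K_1\subseteq_\delta K\subseteq K_2$ that is $O(\delta)$-invariant under every $X_i$.
\end{lem}

\begin{proof}
Regard the $X_i$ as maps $K_2\to M/K_1$. By the min--max formula for noncommutative rank~\cite{FR,IQS}, for large $n$ and generic $C_i$ the rank of $g:K_2^n\to(M/K_1)^n$ is
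\[
\min_{K\subseteq K_2}\Bigl(\dim K_2/K+\dim\bigl(K_1+\textstyle\sum_iX_iK\bigr)/K_1\Bigr).
\]
A generic $g$ is also invertible on $M^n$. Both properties can be attained over a finite extension field, and hence over $\F_p$ by restriction of scalars. By hypothesis the rank is at most $\dim K_2-\dim K_1+O(\delta)$. Thus a minimizing $K$ has $\dim(K_1+\sum X_iK)\le\dim K+O(\delta)$.
\end{proof}

Let $P$ be a power of $p$. For subsets $A,A'$ of $\{1,\dots,r\}$ of size $2P-1$, write $A\sim A'$ if $|A\cap A'|=P-1$. The following characteristic-dependent inequality comes from the method of Frankl and Wilson~\cite{FW}, used in a similar way for index coding by Lubetzky and Stav~\cite{LuSt}.

\begin{lem}\label{lem:FW}
In characteristic $p$, any subspaces $B_A$ indexed by these sets satisfy
\[
\sum_A\dim\frac{B_A}{B_A\cap\sum_{A'\sim A}B_{A'}}\le\binom{r}{P-1}\dim\sum_AB_A .
\]
\end{lem}

\begin{proof}
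Let $B_A'$ be a complement in $B_A$ to the displayed intersection. Let $\phi_A$ be a projection onto $B_A'$ that kills $B_{A'}$ for all $A'\sim A$. Let $w_A$ be the incidence vector of the $(P-1)$-subsets of $A$. By Lucas's theorem, $w_A\cdot w_{A'}=\binom{|A\cap A'|}{P-1}$ is nonzero modulo $p$ exactly when $A'=A$ or $A'\sim A$. So $\phi_A\otimes w_A^T$ is injective on $B_A'\otimes w_A$ and kills every other $B_{A'}'\otimes w_{A'}$. These subspaces are therefore independent.
\end{proof}

\section{Nearly Invariant Subspaces for Arithmetic Groups}\label{sec:rigid}

In this section, we show that a nearly invariant subspace for an approximate representation of $SL_n(\Z)$ can be improved, with constants independent of the dimension. For unitary representations, a link between property~(T) and the expansion of subspaces appears in~\cite{LZ}. We combine the regularity theorem of Gromov and Schoen~\cite{GS} with Matsushima's form of the Bochner identity~\cite{Mat}, and with a scaling argument of the kind used in~\cite{IKN}.

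Let $X(M)$ be the set of decreasing real filtrations of $M$. Any two are split by a common basis, and their distance is the Euclidean distance between their weight vectors in that basis. This is the product of a line with the cone over the Tits building of $M$, so it is a locally finite Euclidean building and is CAT(0). A subspace is a filtration with weights $0$ and $1$. We scale so that the squared distance between two subspaces is their $\dist$.

We use the following published facts about harmonic maps from Riemannian domains to complete CAT(0) spaces.
\begin{enumerate}
\item[(H1)] A harmonic map $u$ into $X(M)$ is locally Lipschitz. Off a closed singular set of Hausdorff codimension at least $2$, it is locally a smooth harmonic map into an apartment. On each compact set there are Lipschitz functions $0\le\psi_i\le1$ that vanish near the singular set, tend to $1$ off it, and satisfy $\int|\nabla du|\,|\nabla\psi_i|\to0$ \cite[Theorem~6.4]{GS}. See also~\cite{BDM}.
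\item[(H2)] The Dirichlet problem has a unique solution~\cite{KS1}. A pointed ultralimit of harmonic maps with locally bounded energies is harmonic, and their pullback tensors converge weakly to its pullback tensor \cite[Theorem~3.11]{KS2}.
\item[(H3)] There is an $e\ge3$ with the following property. Let $\Lambda$ be torsion-free and of finite index in $SL_n(\Z)$, with $n\ge e$. For every isometric action of $\Lambda$, there is an equivariant map of finite energy from $\mathcal H_n=SL_n(\mathbb R)/SO(n)$, because $\Lambda\backslash\mathcal H_n$ retracts with finite energy onto a compact core~\cite{Saper}. There is then an equivariant energy-minimizing sequence that is locally uniformly Lipschitz \cite[Section~2.6]{KS1}.
\end{enumerate}

Identify a tangent space of $\mathcal H_n$ with the traceless symmetric matrices, and take a basis $(X_i)$ orthonormal for the Frobenius inner product. Define parallel tensors
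\[
T_{ijkl}=\langle[X_i,X_j],[X_k,X_l]\rangle,\qquad
Q_{ijkl}=2(\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk})-T_{ijkl}.
\]
Repeated indices are summed. By invariance, $T_{klkm}=\mu\delta_{lm}$ with $\mu>0$. Let $\cC$ be the class of complete CAT(0) spaces such that, for $n\ge3$, the pullback tensor $\pi$ of every harmonic map from an open subset of $\mathcal H_n$ satisfies
\begin{equation}\label{eq:bochner}
Q_{ijkl}\nabla_i\nabla_k\pi_{jl}\ge\tfrac12(n-2)\mu\tr\pi
\end{equation}
in the sense of distributions.

\begin{lem}\label{lem:class}
The class $\cC$ contains every $X(M)$. It is closed under rescaling, passing to closed convex subsets, and pointed ultralimits.
\end{lem}

\begin{proof}
First let $u$ be a real harmonic function with Hessian $h$, and put $\xi_i=Q_{ijkl}h_{jk}u_l$. The Ricci identity is $\nabla_ih_{jk}-\nabla_jh_{ik}=-T_{ijkl}u_l$. For a skew matrix $A$ we have $\sum_{i,j}\langle A,[X_i,X_j]\rangle^2=\sum_j|[A,X_j]|^2=(n+2)|A|^2$, which gives $T_{ijkl}T_{ijkm}=(n+2)\mu\delta_{lm}$. Therefore
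\[
\nabla_i\xi_i=2|h|^2-T_{ijkl}h_{jk}h_{il}+\tfrac12(n-2)\mu|du|^2 .
\]
In a basis diagonalizing $h$, with eigenvalues $h_i$,
\[
T_{ijkl}h_{jk}h_{il}=-2\tr\Bigl(\sum_ih_iX_i^2\Bigr)^2+2\sum_jh_j\Bigl\langle\sum_ih_iX_iX_jX_i,\,X_j\Bigr\rangle\le2|h|^2,
\]
since $Y\mapsto\sum h_iX_iYX_i$ has Hilbert--Schmidt norm $|h|$. Also $2h_{jk}u_l=\nabla_j\pi_{kl}+\nabla_k\pi_{jl}-\nabla_l\pi_{jk}$, so $\xi_i=Q_{ijkl}\nabla_k\pi_{jl}$. Summing over the coordinates of an apartment proves~\eqref{eq:bochner} on the regular set of a harmonic map into $X(M)$.

On that set, $\frac12\Delta|du|^2=|\nabla du|^2-\mu|du|^2$. Test this against $\phi^2\psi_i$, with $\phi$ smooth and compactly supported. By (H1), $\nabla du$ is locally square integrable. The singular set has codimension at least $2$ and $\pi$ is locally bounded, so $\pi\in W^{1,1}_{\rm loc}$. Testing the pointwise inequality against $\phi\psi_i$, with $\phi\ge0$, now gives~\eqref{eq:bochner} as a distribution.

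The assertions about rescaling and convex subsets are immediate. Let $u$ be a harmonic map into an ultralimit of members of $\cC$, and restrict it to a small closed ball. Lift $u$ on finer and finer finite nets, and extend the lifts with uniformly bounded Lipschitz constants, as is possible for CAT(0) targets~\cite{LS}. Replace the extensions by harmonic maps with the same boundary values. These have a common modulus of continuity at the boundary, because their distances to any given point are subharmonic. By (H2), their ultralimit is $u$, and~\eqref{eq:bochner} passes to the limit.
\end{proof}

For a group with a fixed finite generating set, let $\disp(x)$ be the largest distance by which a generator moves $x$.

\begin{defn}
The group is \emph{rigid with constant $\kappa$} if, in every isometric action on a member of $\cC$, each point $x$ is within $\kappa\disp(x)$ of a fixed point.
\end{defn}

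\begin{lem}\label{lem:fixed}
A finitely generated group is rigid if all of its actions on members of $\cC$ have bounded orbits. Finite-index subgroups of $SL_n(\Z)$ are rigid for $n\ge e$.
\end{lem}

\begin{proof}
Suppose a group is not rigid. For each $j$, take an action and a point $x$ with no fixed point within $2j\disp(x)$. Starting at $y=x$, move whenever possible to a point within $j\disp(y)$ having less than half the displacement. The process must stop at a point of positive displacement, since otherwise it reaches or converges to a fixed point that is too close to $x$. Rescale so that this displacement is $2$, and take an ultralimit. We get an action on a member of $\cC$ with $\disp\ge1$ everywhere. Its orbits are unbounded, since a bounded orbit has a fixed circumcenter. This proves the first assertion.

By the first assertion, it remains to treat torsion-free $\Lambda$. Suppose $\Lambda$ has an action with $\disp\ge1$. Take the ultralimit of a minimizing sequence from (H3), with base points at the images of one point of $\mathcal H_n$. The limit action still has $\disp\ge1$. The limit map is equivariant and has finite energy. It is harmonic by (H2), since on small balls a minimizing sequence is asymptotic to its harmonic replacements. Test~\eqref{eq:bochner} on $\Lambda\backslash\mathcal H_n$ against compactly supported cutoffs with uniformly bounded Hessians that equal $1$ on an exhaustion. Such cutoffs are obtained by smoothing with an invariant kernel on $\mathcal H_n$. We get $\int\tr\pi=0$. So the map is constant and its value is fixed, a contradiction.
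\end{proof}

\begin{thm}\label{thm:improve}
Let $G$ be rigid with constant $\kappa\ge1$. There are finitely many relations of $G$, and a constant $C_G$, with the following property. If invertible matrices assigned to the generators satisfy these relations with error at most $\eps$, then every subspace that is $\delta$-invariant under them is within $C\kappa^2\delta$ of a $C_G\eps$-invariant subspace. Here $C$ is absolute.
\end{thm}

\begin{proof}
Enumerate the relations of $G$. By iteration, it suffices to find $j$ such that, when the first $j$ relations have error at most $\delta/j$, every $\delta$-invariant $W$ is within $30\kappa^2\delta$ of a $\delta/2$-invariant subspace. Suppose there is a counterexample for every $j$.

Take the convex sets of filtrations with weights in $[0,1]$, divide distances by $\sqrt\delta$, and form the ultralimit based at the subspaces $W$. A relation of error $\eta$ moves such a filtration by squared distance at most $2\eta$, so $G$ acts on the limit. A nearby fixed point is represented by filtrations $F$ at squared distance at most $3\kappa^2\delta$ from $W$, which each generator $s$ moves by squared distance $o(\delta)$.

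For $\theta\in[1/3,2/3]$, the level subspace $F_\theta$ is within $27\kappa^2\delta$ of $W$. Let $x_i,y_i$ be the weights of $F$ and $sF$ in a common basis, and let $\psi$ truncate to $[1/3,2/3]$. With sums normalized by the dimension,
\[
\int_{1/3}^{2/3}\dist(F_\theta,sF_\theta)\,d\theta=\sum_i|\psi(x_i)-\psi(y_i)| .
\]
The indices with $x_i\in[1/4,3/4]$ have mass at most $48\kappa^2\delta$, so they contribute $o(\delta)$ by Cauchy--Schwarz. Every other index contributes at most $12|x_i-y_i|^2$. Thus some $F_\theta$ is $o(\delta)$-invariant under all the generators, a contradiction.
\end{proof}

Taking $\eps=0$ and arguing with graphs as in Lemma~\ref{lem:center} gives the following.

\begin{cor}\label{cor:commutant}
If a linear map between two semisimple representations of a rigid group intertwines the generators up to rank $\delta$, then it is within rank $O(\delta)$ of an intertwiner.
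\end{cor}

\section{A Rank Test with Constant Loss}\label{sec:test}

In this section, we turn any coarse test for a certain representation into a test that loses only a constant factor.

\subsection{Standard Representations}

For a finite set $I$ of coordinates, let $\cG$ be the semidirect product of $GL_I(\Z[1/p])$ with the following Heisenberg group. It consists of products of commuting \emph{shifts} $S(a)$, commuting \emph{clocks} $Z_c(b)$, and central elements $z_c(u)$. Here $a,b\in\Z[1/p]^I$, $u\in\Z[1/p]$, and $1\le c\le16$. Each is additive in its argument, and
\[
Z_c(b)S(a)=z_c(a\cdot b)S(a)Z_c(b),\quad gS(a)g^{-1}=S(ga),\quad gZ_c(b)g^{-1}=Z_c(g^{-T}b).
\]

Let $q>2$ be a power of $p$, let $m=q-1$, and let $R$ be a finite product of copies of $\F_q$. Let $\omega_1,\dots,\omega_{16}$ be units that generate $R$ as a ring, with $\omega=\omega_1$ primitive in each factor. Then $\cG$ acts on the free $R$-module $V_I$ with basis $\{[x]:x\in(\Z/m)^I\}$ by
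\[
S(a)[x]=[x+a],\qquad Z_c(b)[x]=\omega_c^{\,b\cdot x}[x],\qquad g[x]=[gx].
\]
A representation $V_I\otimes_RL$, where $L$ is a finite $R$-module, is called \emph{standard}. Neither $\cG$ nor any constant below depends on $q$, $R$, or the $\omega_c$.

Divide the coordinates into \emph{blocks} of size $e$. For one block, let $\Gamma$ be generated by the level-$P$ congruence subgroup of $SL_e(\Z)$ and the shifts and clocks with integer arguments. Its image spans the semisimple algebra $\End_R(V_I)$, whose modules are exactly its standard representations. Now take $r+1$ blocks. Let $\Gamma_i$ be the copy of $\Gamma$ on block $i$. Let $\Gamma^+$ be generated by the elementary matrices of $SL_{e(r+1)}(\Z)$ and the elements $S(a)$ and $Z_c(a/P)$, where $a$ runs over the coordinate vectors.

Let $D$ be multiplication by $P$ on one block. The following groups are rigid: $\Gamma$; the group $\Gamma\cap D^{-1}\Gamma D$; and the group on two blocks generated by the diagonal level-$P$ subgroup and all integer shifts and clocks. Indeed, the linear part has bounded orbits by Lemma~\ref{lem:fixed}. Up to finite index, each coordinate shift or clock is a commutator of an element of the linear part with one of finitely many fixed elements, and each $z_c(u)$ is a commutator of a shift with a clock. So all orbits are bounded. Each of these groups spans the full algebra on its blocks, because $x\mapsto x^P$ is an automorphism of $R$.

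The same argument applies to the subgroup of $\Gamma^+$ on any two blocks. Every element of $\Gamma^+$ is a product of $O(r^2)$ elements of such subgroups, by the bounded generation theorem of Carter and Keller~\cite{CK}. Hence $\Gamma^+$ is rigid with constant $C_Pr^2$. Here and below, $C_P$ denotes a constant independent of $r$.

We assign invertible matrices to a finite subset of $\cG$ and impose a finite list of relations of $\cG$. These are chosen to include all elements and identities used in this section, among them the relations that Theorem~\ref{thm:improve} requires for $\Gamma$ and $\Gamma^+$. We call them the \emph{group relations}. They depend only on $p$, $P$, and $r$.

\begin{lem}\label{lem:joint}
There is an absolute exponent $a_0$ with the following property. If the group relations hold with error $\eps$, and the generators of $\Gamma_1$ are $\delta$-close to a standard representation, then the generators of $\Gamma^+$ are $(C_Pr^{a_0}\delta+O(\eps))$-close to a standard representation.
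\end{lem}

\begin{proof}
In this proof, ``near'' means within $C_Pr^{O(1)}\delta+O(\eps)$, with an absolute exponent.

Transport all matrices to the space of the standard representation $\rho_1$ of $\Gamma_1$. Conjugating by the matrices of block transpositions gives exact standard representations $\rho_i$ of the $\Gamma_i$, near the given generators. By two applications of Corollary~\ref{cor:commutant}, every element of the algebra of $\rho_i$ nearly commutes with every element of the algebra of $\rho_j$, for $i\ne j$. Make the space an $R$-module through $\rho_1$. By Lemma~\ref{lem:center} for the units of $R$, all these elements are near $R$-linear maps. By Lemma~\ref{lem:character}, $\rho_i(z_c(u))$ is near $\omega_c^u$, first on average and then for every integer $u$. We apply Lemmas~\ref{lem:stable} and~\ref{lem:character} in each factor of $R$ and add the errors.

The products $\prod_i\rho_i(S(a_i)Z_1(b_i))$ thus form an approximate projective representation of $(\Z/m)^{2e(r+1)}$. Its twisted group algebra over $R$ is $\End_R(V_I)$. By Lemma~\ref{lem:stable}, it is near a standard representation $\rho$. The representations $\rho$ and $\rho_i$ nearly agree on a finite group that spans the algebra of block $i$. By Lemma~\ref{lem:center}, they nearly agree on that whole algebra.

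Call $g\in\cG$ \emph{correct} if its matrix $X_g$ is near $\rho(g)$. The generators of each $\Gamma_i$ are correct. Let $g$ be either $D$ on one block, or the shear $U_1$ that adds one block to another. Then $g$ conjugates the generators of the second or third rigid group above into words in correct generators, and commutes with the remaining blocks. By Corollary~\ref{cor:commutant} and Lemma~\ref{lem:center}, $\rho(g)^{-1}X_g$ is near the commutant of $\rho$. So conjugation by $g^{\pm1}$ preserves correctness.

In particular, $Z_c(a/P)$ is correct. Let $U_B$ add $B$ times one block to another. For an elementary matrix $\gamma=1+PE_{kl}$ in the target block, $\gamma\,(U_1\gamma^{-1}U_1^{-1})=U_{PE_{kl}}$ is correct. Conjugation by $D^{-1}$ shows that $U_{E_{kl}}$ is correct for $k\ne l$. All other elementary matrices are words of bounded length in these.
\end{proof}

\subsection{The Test}

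Fix $P>a_0+4$, and then fix a sufficiently large $r$. For each $(2P-1)$-subset $A$ of $\{1,\dots,r\}$, define vectors of length $r+1$ by
\[
v_A=(1_A,\,1),\qquad v_A^*=P^{-1}(1_A,\,1-P).
\]
Then $v_A^*\cdot v_A=1$, and $v_A^*\cdot v_{A'}=0$ for $A\sim A'$. Embed $\Gamma$ in $\Gamma^+$ by
\[
g\mapsto1+(g-1)\otimes v_Av_A^{*T},\qquad S(a)\mapsto S(a\otimes v_A),\qquad Z_c(b)\mapsto Z_c(b\otimes v_A^*).
\]
This copy is conjugate in $\cG$ to $\Gamma_1$, since $\Z[1/p]$ is a principal ideal domain. Write $\sigma_A$ for the tuple of matrices assigned to its generators.

The \emph{core} consists of the matrices assigned to elements of $\cG$, together with any fixed number of additional matrices. We also introduce $N$ \emph{spare blocks} $\sigma_j$, each a tuple of invertible matrices indexed by the generators of $\Gamma$, and invertible matrices $\tau_{A,j}$. We impose:
\begin{enumerate}
\item[(R1)] The group relations hold.
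\item[(R2)] Every core matrix commutes with every $\sigma_j$.
\item[(R3)] Conjugation by $\tau_{A,j}$ exchanges $\sigma_A$ and $\sigma_j$. It fixes $\sigma_{j'}$ for $j'\ne j$, and $\sigma_{A'}$ for $A'\sim A$.
\end{enumerate}
These hold exactly in a standard representation on $r+1+N$ blocks, if the additional matrices are $R$-linear and do not involve the last $N$ blocks. For $\tau_{A,j}$ one takes the reflection $1-(v_A-u_j)(v_A^*-u_j)^T$ on blocks, where $u_j$ is the coordinate vector of the $j$th spare block.

\begin{thm}\label{thm:test}
There is a constant $c_0>0$ with the following property. Suppose (R1)--(R3) hold on $M$ with error at most $\eps$, and the generators of $\Gamma_1$ are $\beta$-close to a standard representation, where
\[
0<\eps\le\beta\le c_0,\qquad 2^{-c_0\sqrt N}\beta\le\eps .
\]
Then some $M^n$ has subspaces $K,Y$ that are $O(\eps)$-invariant under the core, such that $Y/(Y\cap K)$ has dimension at least $1/2$, and the generators of $\Gamma^+$ on it are $O(\eps)$-close to a standard representation.
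\end{thm}

The idea is to discard the part of $M$ on which many spare blocks are faulty. That part can be chosen nearly invariant under the core. Lemma~\ref{lem:FW} will show that the faults of different blocks overlap, so that almost none remain afterward.

\begin{proof}
Let $\sigma$ be any of our tuples for $\Gamma$. A \emph{link} for $\sigma$ is a $C_1\eps$-invariant subspace $G\subseteq M\oplus V$, where $V$ is a standard representation of $\Gamma$. The constant $C_1$ is chosen so that Theorem~\ref{thm:improve} produces links. Let $K_G=G\cap M$, and let $Y_G$ be the projection of $G$ to $M$. For subspaces $K,Y\subseteq M$, define
\[
b_\sigma(K,Y)=\min_G\bigl(\dim K_G/(K_G\cap K)+\dim Y/(Y\cap Y_G)\bigr).
\]
This is $1$-Lipschitz in each argument, decreasing in $K$, and increasing in $Y$. We write $b_A$ and $b_j$ for $b_{\sigma_A}$ and $b_{\sigma_j}$. We need three more properties.

First,
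\begin{equation}\label{eq:submod}
b_\sigma(K+K',Y+Y')+b_\sigma(K\cap K',Y\cap Y')\le b_\sigma(K,Y)+b_\sigma(K',Y')+O(\eps).
\end{equation}
To see this, take optimal links $G,G'$ and form
\begin{align*}
&\{(x+x',v,v'):(x,v)\in G,\ (x',v')\in G'\},\\
&\{(x,v,v'):(x,v)\in G,\ (x,v')\in G'\}.
\end{align*}
Their associated pairs are $(K_G+K_{G'},Y_G+Y_{G'})$ and $(K_G\cap K_{G'},Y_G\cap Y_{G'})$. Both subspaces are $O(\eps)$-invariant, so they are within $O(\eps)$ of links. The dimension formula gives~\eqref{eq:submod}.

Second, if an invertible $g$ conjugates $\sigma$ to $\sigma'$ up to rank $O(\eps)$, then
\begin{equation}\label{eq:conj}
b_{\sigma'}(gK,gY)=b_\sigma(K,Y)+O(\eps).
\end{equation}
This follows by applying $g\oplus1$ to a link and using Theorem~\ref{thm:improve}.

Third, if $K,Y$ are $\delta$-invariant under $\sigma$, with $\delta\ge\eps$, then
\begin{equation}\label{eq:window}
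\sigma\text{ on }Y/(Y\cap K)\text{ is }C_P(b_\sigma(K,Y)+O(\delta))\text{-close to a standard representation.}
\end{equation}
Indeed, for an optimal link, the image of $(G+K)\cap(Y\oplus V)$ in $Y/(Y\cap K)\oplus V$ is $O(\delta)$-invariant. Its intersection with the first summand, and the cokernel of its projection to that summand, have dimension at most $b_\sigma(K,Y)$. Its intersection with $V$ and its projection to $V$ are within $O(\delta)$ of subrepresentations, by Theorem~\ref{thm:improve}. The corresponding subquotient of $V$ is standard, and the image is near the graph of the required map.

Let $\Phi=\Ex_jb_j$. For a small constant $\alpha>0$, chosen below, and $|s|\le1/2$, let $E(s)=(K(s),Y(s))$ minimize
\[
\Psi_s(K,Y)=\Phi(K,Y)+\alpha(1-s)\dim K+\alpha(1+s)\codim Y .
\]
Only finitely many values of $s$ will be used. The minima do not increase when $M$ is replaced by a multiple. After one such replacement, we may assume that no further one lowers any of them by more than $\eps$. By~\eqref{eq:conj} and Theorem~\ref{thm:improve}, $\Phi(0,M)=O(\beta)$. Hence
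\begin{equation}\label{eq:small}
\Phi(E(s)),\ \dim K(s),\ \codim Y(s)=O(\beta).
\end{equation}

Take a step size $\Delta\ge8/(\alpha N)$ and put $\delta=\eps/\Delta$. For $s\ge0$, let $W(s)=(K(s),Y(-s))$. Write $(K,Y)\preceq(K',Y')$ if $K\subseteq_\delta K'$ and $Y'\subseteq_\delta Y$.

\begin{claim}\label{cl:nested}
Each component of $E(s)$ is contained, up to $O(\delta)$, in the corresponding component of $E(s')$, for $s'\ge s+\Delta$. For $\tau=1$ or $\tau=\tau_{A,j}$, and $s\ge0$,
\begin{equation}\label{eq:sandwich}
\tau W(s)\preceq W(s+\Delta),\qquad W(s)\preceq\tau W(s+\Delta).
\end{equation}
There is also a pair $W'$, $O(\delta)$-invariant under the core, with $W(s)\preceq W'\preceq W(s+\Delta)$.
\end{claim}

\begin{proof}
Suppose $(K,Y)$ and $(K',Y')$ minimize $\Psi_s+\psi$ and $\Psi_{s'}+\psi'$ up to $O(\eps)$, where $\psi,\psi'$ are $2/N$-Lipschitz. Let $u=\dim K/(K\cap K')+\dim Y/(Y\cap Y')$. Compare the first pair with the intersection, and the second with the sum. By~\eqref{eq:submod}, $\alpha\Delta u\le4u/N+O(\eps)$, so $u=O(\delta)$. This proves the first assertion.

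By (R3) and~\eqref{eq:conj}, composing $\Phi$ with $\tau_{A,j}^{\pm1}$ changes it by $(b_A-b_j)/N+O(\eps)$. So the same comparison proves~\eqref{eq:sandwich}.

Finally, let $g=\sum C_i\otimes X_i$ be invertible, where the $X_i$ are core matrices or $1$. By (R2) and~\eqref{eq:conj}, $g$ preserves $\Psi_s$ on $M^n$ up to $O(\eps)$. So both $E(s)^n$ and $gE(s)^n$ minimize it up to $O(\eps)$. The comparison gives the hypothesis of Lemma~\ref{lem:select} for $K(s),K(s+\Delta)$, and also for $Y(-s-\Delta),Y(-s)$.
\end{proof}

From~\eqref{eq:conj} and~\eqref{eq:sandwich}, averaged over $j$, we get
\begin{equation}\label{eq:transfer}
b_A(W(s+\Delta))\le\Phi(W(s))+O(\delta)\quad\text{for every }A.
\end{equation}

\begin{claim}\label{cl:halve}
If $0\le s\le1/2-4\Delta$, then $\Phi(W(s+4\Delta))\le\frac12\Phi(W(s))+O(\delta)$.
\end{claim}

\begin{proof}
Write $W_i=(K_i,Y_i)=W(s+i\Delta)$ and $\varphi=\Phi(W_0)$. We omit additive terms $O(\delta)$ throughout this proof. Choose a nearly invariant $W'=(K',Y')$ with $W_2\preceq W'\preceq W_3$. Then $W_1\preceq\tau_{A,j}W'\preceq W_4$ for all $A,j$.

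\emph{Step 1: one pair that works for every $A$.}
By~\eqref{eq:transfer}, $b_A(W')\le\varphi$. The same bound holds for $\Gamma_1$, since it is conjugate to $\sigma_A$ by a core matrix. Apply~\eqref{eq:window} and Lemma~\ref{lem:joint} on $Y'/(Y'\cap K')$. Lift the graph of the resulting map to $M\oplus V$, and improve it by Theorem~\ref{thm:improve} for $\Gamma^+$. This gives $K^*\supseteq K'$ and $Y^*\subseteq Y'$ such that
\begin{equation}\label{eq:joint}
b_A(K^*,Y^*)=0\ \text{ for all }A,\qquad \dim K^*/K'+\dim Y'/Y^*\le B\varphi,
\end{equation}
where $B=C_Pr^{a_0+4}$. Since $P>a_0+4$, we may assume that $r$ was chosen so large that $16B\binom r{P-1}\le\binom r{2P-1}$. Put $\lambda=16B$.

\emph{Step 2: the neighbors of some $A$ nearly suffice for $A$.}
Let $K_A^+$ minimize $b_A(K,Y')+\lambda^{-1}\dim K$ over $K\supseteq K'$. Let $Y_A^-$ minimize $b_A(K',Y)+\lambda^{-1}\codim Y$ over $Y\subseteq Y'$. Put $K_A=K^*\cap K_A^+$ and $Y_A=Y^*+Y_A^-$. By~\eqref{eq:submod},
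\begin{align*}
b_A(K_A,Y^*)&\le b_A(K^*,Y^*)+b_A(K_A^+,Y')-b_A(K_A^++K^*,Y'),\\
b_A(K_A,Y_A)&\le b_A(K_A,Y^*)+b_A(K',Y_A^-)-b_A(K',Y_A^-\cap Y^*).
\end{align*}
Minimality and~\eqref{eq:joint} then give $b_A(K_A,Y_A)\le B\varphi/\lambda=\varphi/16$.

Apply Lemma~\ref{lem:FW} to the subspaces $K_A/K'$ of $K^*/K'$, and to the annihilators of the $Y_A/Y^*$ in the dual of $Y'/Y^*$. For some $A$, the two terms indexed by $A$ sum to at most $\varphi/16$. For this $A$,
\begin{equation}\label{eq:neighbors}
b_A\Bigl(\sum_{A'\sim A}K_{A'}^+,\ \bigcap_{A'\sim A}Y_{A'}^-\Bigr)\le\varphi/8 .
\end{equation}

\emph{Step 3: one pair that works for every spare block.}
For $A'\sim A$, let $K_{A'}^{++}$ minimize $b_{A'}(K,Y_1)+(2\lambda)^{-1}\dim K$ over $K\supseteq K_4$. Let $Y_{A'}^{--}$ minimize $b_{A'}(K_1,Y)+(2\lambda)^{-1}\codim Y$ over $Y\subseteq Y_4$. Since $b_{A'}(W_1)\le\varphi$, these differ from $K_4$ and $Y_4$ by at most $2\lambda\varphi$ each.

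Let $\tau=\tau_{A,j}$, which commutes with $\sigma_{A'}$. Then $\tau K_{A'}^+$ nearly minimizes $b_{A'}(K,\tau Y')+\lambda^{-1}\dim K$ over $K\supseteq\tau K'$. Let $u$ be its dimension modulo $K_{A'}^{++}$. Since $\tau K'\subseteq_\delta K_4$, the two minimality properties give
\begin{align*}
b_{A'}(\tau K_{A'}^+\cap K_{A'}^{++},\tau Y')&\ge b_{A'}(\tau K_{A'}^+,\tau Y')+u/\lambda,\\
b_{A'}(\tau K_{A'}^++K_{A'}^{++},Y_1)&\ge b_{A'}(K_{A'}^{++},Y_1)-u/(2\lambda).
\end{align*}
Since $\tau Y'\subseteq_\delta Y_1$, adding these and using~\eqref{eq:submod} shows that $u=O(\delta)$. In the same way, \eqref{eq:submod} for $(\tau K',\tau Y_{A'}^-)$ and $(K_1,Y_{A'}^{--})$ shows that $Y_{A'}^{--}\subseteq_\delta\tau Y_{A'}^-$.

Put $K''=\sum_{A'\sim A}K_{A'}^{++}$ and $Y''=\bigcap_{A'\sim A}Y_{A'}^{--}$. These do not depend on $j$. Conjugating~\eqref{eq:neighbors} by each $\tau_{A,j}$ gives $\Phi(K'',Y'')\le\varphi/8$.

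\emph{Step 4: use of optimality.}
Let $s'=s+4\Delta$. Apply~\eqref{eq:submod} to $(K'',Y_4)$ and $E(s')$, and then to $(K'',Y'')$ and $E(-s')$. By Claim~\ref{cl:nested} and the minimality of $E(\pm s')$,
\begin{align*}
\Phi(K_4,Y_4)&\le\Phi(K'',Y_4)+\alpha\dim K''/K_4\\
&\le\Phi(K'',Y'')+\alpha\dim K''/K_4+\alpha\dim Y_4/Y''\\
&\le\Bigl(\tfrac18+4\alpha\lambda\tbinom r{2P-1}\Bigr)\varphi .
\end{align*}
Choose $\alpha$ so that the last coefficient is at most $1/2$.
\end{proof}

Start at $s=0$ and apply Claim~\ref{cl:halve} with $\Delta=1/(20i^2)$ for $i=i_0,i_0-1,\dots,1$, where $i_0=\lfloor\sqrt{\alpha N/160}\rfloor$. We end at some $s<1/3$ with
\[
\Phi(W(s))\le2^{-i_0}O(\beta)+O(\eps)\sum_{i\ge1}i^22^{-i}=O(\eps).
\]
With $\Delta=1/20$, take a nearly invariant pair between $W(s+\Delta)$ and $W(s+2\Delta)$. Its subquotient has dimension at least $1/2$ by~\eqref{eq:small}, if $c_0$ is small. The theorem follows from~\eqref{eq:transfer}, \eqref{eq:conj}, \eqref{eq:window}, and Lemma~\ref{lem:joint}.
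\end{proof}

\section{An Algebra That Amplifies Rank Errors}\label{sec:amplify}

In this section, we attach to each system a finite algebra whose approximate representations yield assignments with smaller error.

Let $\cS$ be a system and let $t\ge2$. Put $Q=p^3$, $h=t^3$, and $T=2h$. Let $L_i$ be the $\F_Q$-span of the words of length at most $i$ in the variables, modulo all $u\varrho w$ with $|u|+|w|+2\le i$, where $\varrho$ is the difference of the two sides of a relation. Let $\cA$ be the algebra of lower triangular $T\times T$ matrices whose $(b,a)$ entry lies in $L_{b-a}$. Let $\nu=\sum_{a\le h}E_{a+h,a}\in\cA$.

\begin{thm}\label{thm:amplify}
Let $M$ be a space over $\F_q\supseteq\F_Q$, and let $\eps$ be smaller than a suitable constant. Suppose $f:\cA\to\End(M)$ satisfies
\[
f(x+y)\approx_\eps f(x)+f(y),\qquad f(xy)\approx_\eps f(x)f(y),\qquad f(\lambda)\approx_\eps\lambda
\]
for all $x,y\in\cA$ and $\lambda\in\F_Q$, and that $\rk f(\nu)\ge1/2-O(\eps)$. Then $\val(\cS)=O(\eps/t)$. The constants are independent of $\cS$ and $t$.
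\end{thm}

\begin{proof}
The unit group of $\cA$ has a normal $p$-subgroup with quotient the diagonal torus $(\F_Q^*)^T$. So Lemma~\ref{lem:stable} applies, and we may assume that $f\approx_\eps\rho$ on all units, where $\rho$ is a representation. Decompose $M$ into weight spaces for the torus. Let $M_a$ have the weight $\chi_a$ given by the $a$th coordinate, and put $n_a=\dim M_a$.

The other weights have total dimension $O(\eps)$. Indeed, $\rho(\lambda)\approx_\eps\lambda$ accounts for those that involve at most one coordinate. For the rest, use $1+\rho(x)\approx_\eps\rho(1+x)$, where the diagonal entries of $x$ are independent and uniform in $\F_Q\setminus\{0,-1\}$. Suppose $\chi$ involves two coordinates, and fix all the others. As a matrix indexed by these two coordinates, $1+\chi(x)$ has rank $2$, whereas $\chi(1+x)$ has rank $1$. So they differ with probability at least $Q^{-2}$.

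For a set $J$ of two or three indices, let $s(J)$ be the total dimension of the weights that involve exactly the coordinates in $J$. Thus $\sum_Js(J)=O(\eps)$. For $a<b$, let $A_{ba}(w):M_a\to M_b$ be the indicated component of $\rho(1+wE_{ba})$. We claim that on $M_c$, up to rank $O(s(\{a,b,c\}))$,
\begin{equation}\label{eq:root}
\rho(1+wE_{ba})=\begin{cases}1+A_{ba}(w)&\text{if }c=a,\\ 1&\text{if }c\ne a.\end{cases}
\end{equation}
Let $\gamma=\chi_b/\chi_a$ and $w\ne0$. The group $1+\F_QwE_{ba}$ has order $Q$, and the augmentation ideal of its group algebra is generated by three torus eigenvectors, of weights $\gamma,\gamma^p,\gamma^{p^2}$. They act on the sum of the weight spaces for the $\chi_c\gamma^k$. Apart from a part of dimension at most $s(\{a,b,c\})$, this sum is $M_c$ or $M_a\oplus M_b$. Modulo $Q-1$, neither $p$ nor $p^2$ is $0$ or $\pm1$, and $1\ne0,-1$. So the only component of these generators that avoids the small part goes from $M_a$ to $M_b$. This proves~\eqref{eq:root}.

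The addition and commutator identities for elementary matrices now give
\begin{equation}\label{eq:compose}
A_{ba}(w+w')=A_{ba}(w)+A_{ba}(w'),\qquad A_{cb}(w)A_{ba}(w')=A_{ca}(ww'),
\end{equation}
up to rank $O(\sum s(J))$, where $J$ runs over subsets of the indices involved.

For $a\le h$, let $R_a=\rk A_{a+h,a}(1)$ and $\delta_a=n_a+n_{a+h}-2R_a\ge0$. Since $1+\nu=\prod_a(1+E_{a+h,a})$, equation~\eqref{eq:root} gives $\sum R_a\ge1/2-O(\eps)$. Hence $\sum\delta_a=O(\eps)$.

Choose $a\le h$ uniformly. Choose $b_1<\dots<b_{2t}$ independently and uniformly from the $2t$ consecutive intervals of length $\lfloor(h-1)/(2t)\rfloor$ that follow $a$. Put $c_i=b_{2t+1-i}$ and $r_i=\rk A_{c_ib_i}(1)$ for $i\le t$. Let $s^*$ be the sum of $s(J)$ over all $J\subseteq\{b_1,\dots,b_{2t}\}$. Any given pair of indices is chosen with probability $O(t^2/T^2)$, so $\Ex s^*=O(\eps/(tT))$.

In the next two estimates we omit terms $O(s(J))$. They have expectation $O(\eps/T)$, because each random index takes each value with probability $O(1/T)$. By~\eqref{eq:compose}, $R_a\le r_1$. Next, let $b\le h$ be congruent to $b_t$ modulo $h$. One index $a^*\in\{a,a+h\}$ lies strictly between $b$ and $b+h$, and so
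\[
r_t\le n_{b_t}\le R_b+\delta_b\le n_{a^*}+\delta_b\le R_a+\delta_a+\delta_b .
\]
It follows that $u=(R_a-r_1)_++(r_t-R_a)_++ts^*$ has expectation $O(\eps/T)$, while $\Ex R_a\ge1/(2T)$. Fix an outcome with $R_a>0$ and $u=O(\eps)R_a$. For some $i<t$ we have $r_{i+1}-r_i\le u/(t-1)$. Also $r_i\ge r_1-O(s^*)\ge R_a/2$.

Write $A=A_{c_ib_i}$. For variables $x,y$, equation~\eqref{eq:compose} gives, up to rank $O(s^*)$,
\[
\begin{pmatrix}A(1)&A(y)\\A(x)&A(xy)\end{pmatrix}
=\begin{pmatrix}A_{c_ic_{i+1}}(1)\\A_{c_ic_{i+1}}(x)\end{pmatrix}
A_{c_{i+1}b_{i+1}}(1)
\begin{pmatrix}A_{b_{i+1}b_i}(1)&A_{b_{i+1}b_i}(y)\end{pmatrix}.
\]
Choose maps $B,C$ such that $CA(1)B$ is the identity on a space of dimension $r_i$, and put $X(w)=CA(w)B$. Taking a Schur complement gives
\[
\rk\bigl(X(xy)-X(x)X(y)\bigr)\le r_{i+1}-r_i+O(s^*)\le O(\eps/t)\,r_i .
\]
The map $X$ is additive up to rank $O(s^*)$, and the relations of $\cS$ hold in its domain $L_{c_i-b_i}$. So $X$ is an assignment with error $O(\eps/t)$.
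\end{proof}

\section{Compression of Systems}\label{sec:compress}

In this section, we replace a system of size about $d$ by one of size $(\log d)^{O(1)}$. We begin with two lemmas whose losses are large. Theorem~\ref{thm:test} will absorb them.

\begin{lem}\label{lem:succinct}
Given a Turing machine description of length at most $s$, one can construct in time $s^{O(1)}$ a system $\cP'$ with the following property. Suppose the machine prints, within $2^s$ steps, a system $\cP$ with a fixed list of marked variables.
\begin{enumerate}
\item[(a)] In an assignment for $\cP'$ with error $\eta$, the marked variables are $2^{O(s)}\eta$-close to those of an assignment for $\cP$ with error $2^{O(s)}\eta$.
\item[(b)] Given an assignment for $\cP$ with error $\eta$, a multiple of its marked matrices extends to an assignment for $\cP'$ with error $O(\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Use a bounded number of registers of $O(s)$ bits, with a system of $2\times2$ matrix units for each bit, and require different systems to commute. Register swaps, cyclic increments, and projections on given values are polynomials of size $s^{O(1)}$ in these units. Given an assignment, let $L$ be the image of the product of all the upper left units. Products of matrix units define a map from $(\text{register space})\otimes L$ to $M$. It shows that the units are $2^{O(s)}\eta$-close to exact ones.

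A variable that commutes with the diagonal units of some registers, and with all units of the others, is then near an array of operators on $L$. A relation among arrays holds at every address with error $2^{O(s)}\eta$.

Introduce arrays for the indicator functions of the machine's space-time tableau, and impose the initial condition and the local transition rule. The common kernel of all their errors has codimension $2^{O(s)}\eta$. On it, by induction on time, each entry acts as the correct scalar. We may arrange that the final tape holds, at an address encoding a relation type and $(i,j,k)$, the bit saying whether that relation belongs to $\cP$. Introduce one more array $(X_i)$. For each type, require the product of this bit with the corresponding relation among $X_i,X_j,X_k$ to vanish. Require each marked variable to commute with all the units and to equal its entry of the array. Both assertions follow.
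\end{proof}

From now on, $q=p^n$ with $6\mid n$. The ring $R$ has one factor $\F_q$ for each primitive element of $\F_q$, and $\omega$ equals that element in that factor. This spares us from computing a primitive element. Each $\omega_c$ will be either a given power of $\omega$ or a given element of $\F_q^*$, embedded diagonally. One of them will generate $\F_q$ over $\F_p$, so together they generate $R$.

\begin{lem}\label{lem:coarse}
From these data one can construct, in time $n^{O(1)}$, a system $\cP$ with marked variables for the generators of $\Gamma$ such that:
\begin{enumerate}
\item[(a)] In an assignment with error $\eta$, the marked variables are $(2^{(\log n)^{O(1)}}\eta+O(1/q))$-close to a standard representation.
\item[(b)] Some standard representation with $L$ free and nonzero extends to an assignment with error $O(1/q)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\ell\in\{2,3\}\setminus\{p\}$, so that $\ell\mid q-1$, and take $s=O(n)$ with $\ell^s\ge q^2$. Introduce a variable $y$ satisfying a defining polynomial of $\F_q$ and commuting with all other variables. Introduce the usual shift and clock matrices of order $\ell$ for $es$ digits in base $\ell$. Introduce also $n^{O(1)}$ central variables of order $\ell$, whose eigenvalues we read as a witness string. Local polynomial relations say that this string lists a primitive element $\omega$, a certificate of primitivity~\cite{Pratt}, all the powers $\omega_c^{\ell^i}$ for $i<s$, and a computation that checks them.

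Given an assignment, restrict to the kernel of the polynomial in $y$, make the other matrices $\F_q$-linear by Lemma~\ref{lem:center}, and apply Lemma~\ref{lem:stable} to ordered products of the digit and witness matrices. Then discard the invalid witnesses. These steps cost $n^{O(1)}\eta$. The space becomes $\F_q[(\Z/\ell^s)^e]\otimes L$, where the witness makes $L$ an $R$-module.

Write each coordinate as $x+mx'$ with $0\le x<m$. Apart from a fraction $O(1/q)$ of the space, the action on the residues $x$ is a standard representation. Its generators are given by algebraic circuits in our variables, of size $n^{O(1)}$ and depth $(\log n)^{O(1)}$, as follows. Residues, sums, and comparisons of integers have Boolean circuits of this size and depth. A clock is a product over the digits of the listed powers. A shift modulo $\ell^s$ by a constant, or by an amount read from another coordinate, is a product of controlled shifts by powers of $\ell$. Addition of $a$ modulo $m$ is a shift by $a$ or by $a-m$, according to a comparison.

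Define the marked variables by these circuits. Each layer multiplies rank errors by at most a constant, which proves (a). For (b), take one valid witness for each primitive element, and compress all matrices to the standard part.
\end{proof}

\begin{thm}\label{thm:compress}
There are a constant $d_*$ and an algorithm that, given $d\ge d_*$ and a program $\Pi$ of length at most $\log_2d$, outputs in time $(\log d)^{O(1)}$ a system $\cS'$ with the following property. If $\Pi$, on input $d+1$, prints a system $\cS$ within $d+1$ steps, then
\begin{align}
\val(\cS')<2^{-d}&\ \Longrightarrow\ \val(\cS)<2^{-(d+1)},\label{eq:sound}\\
\val(\cS)<2^{-(d+1)^2}&\ \Longrightarrow\ \val(\cS')<2^{-d^2}.\label{eq:complete}
\end{align}
\end{thm}

\begin{proof}
Let $t$ be a large constant, chosen at the end, and form $\cA$ from $\cS$. It has dimension $d^{O(1)}$. In this proof, exponents of $d$ and of $\log d$ may depend on $t$.

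\emph{Step 1: encoding $\cA$ in a field.}
Let $n_1$ be the least multiple of $6$ that is at least $d^3$ and $\dim_{\F_p}\cA$. Put $n_2=n_1+1$, $n_3=n_1n_2+1$, and $q=p^{n_1n_2n_3}$. Let $F_i\subseteq\F_q$ have degree $n_i$, let $F_0=F_1F_2$, and let $q_0=|F_0|$. Then $F_0=F_1\otimes F_2$ and $\F_q=F_0\otimes F_3$.

Choose $\F_p$-linear surjections $\pi_i:F_i\to\cA$ with $\pi_i(1)=1$, for $i=1,2$. Define $\pi_0$ on $F_0$ by $\pi_0(xy)=\pi_1(x)\pi_2(y)$. Let $\pi=\pi_0\Tr$, where $\Tr$ is the trace from $\F_q$ to $F_0$. Every linear map $F_3\to F_0$ has the form $v\mapsto\Tr(cv)$. Choose $c$ so that its image is $\ker\pi_0$. Then
\begin{equation}\label{eq:kernel}
\ker\pi=\{u^{q_0}-u+cv:u\in\F_q,\ v\in F_3\}.
\end{equation}
Choose $\theta$ with $\Tr\theta=1$, a generator $\lambda$ of $\F_Q$ over $\F_p$, and $\lambda',\nu'$ with $\pi(\lambda')=\lambda$ and $\pi(\nu')=\nu$.

The sixteen constants $\omega_c$ are: $\omega$; a generator of $\F_q$ over $\F_p$; the power $\omega^{q_0}$; the three powers $\omega^{m/|F_i^*|}$, for $i=1,2,3$; and ten nonzero elements whose differences in pairs are $c,\theta,\lambda,\lambda',\nu'$. The fields, these elements, and these exponents can be found in time $d^{O(1)}$, by~\cite{Shoup} and linear algebra.

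\emph{Step 2: obtaining a standard representation.}
Apply Lemma~\ref{lem:succinct} to the machine that runs $\Pi$, carries out Step~1, and prints the system of Lemma~\ref{lem:coarse}. Identify its marked variables with the generators of $\Gamma_1$. Add (R1)--(R3), with $N$ a sufficiently large fixed power of $\lceil\log d\rceil$. Finally, add the core variables and relations of Steps~3 and~4. They form a fixed list, independent of $d$, $t$, and $\Pi$, and we take $r$ large enough to supply the coordinates they use. This defines $\cS'$.

Suppose $\cS'$ has an assignment with error less than $\eps=2^{-d}$. By Lemmas~\ref{lem:succinct} and~\ref{lem:coarse}, Theorem~\ref{thm:test} applies with $\beta=2^{(\log d)^{O(1)}}\eps$. So we may assume that $\Gamma^+$ acts exactly on $V_I\otimes_RL\ne0$, and that the core relations hold with error $O(\eps)$. Below, ``near'' means within rank $O(\eps)$. Events of probability $O(p^{-n_1})$ are negligible.

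\emph{Step 3: tables and substitutions.}
We say that a variable is \emph{supported on} a set $J$ of coordinates if we require it to commute with the generators of conjugates of $\Gamma_1$, by signed permutation matrices, on $e$-subsets that cover $I\setminus J$. By Corollary~\ref{cor:commutant} and Lemma~\ref{lem:center}, it is then near an $R$-linear operator that involves only $J$ and $L$. Every new variable will have a support. Replace them by such operators, and pass to a factor of $R$ on which the total error is no worse than average. Now $R=\F_q$, and $\xi_i=\omega^{x_i}$ identifies each coordinate with $\F_q^*$.

A \emph{table} is a variable $X$ supported on $J$ that also commutes with the shears $x_j\mapsto x_j+x_i$, for $i\in J$ and one $j\notin J$. It nearly commutes with every power of the clock of $j$, and therefore with every power of the clock of each $i\in J$. By Lemma~\ref{lem:center}, it is near a block diagonal matrix with blocks $X(\xi_J)\in\End(L)$. Conjugation by elements of $\Gamma^+$ lets us rename an argument, multiply it by another coordinate, or multiply it by $\omega$. A relation among tables says that the blockwise relation holds with average error $O(\eps)$.

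Call a scalar function $g(\xi)$ \emph{available} if our relations force some polynomial in the variables to be near multiplication by $g$. The $\xi_i$ and $\omega_c$ are available, and so are sums and products of available functions. If $\omega^u$ is one of our constants, then $\xi^u$ is made available by an invertible table with
\[
X(\xi\xi')=X(\xi)X(\xi'),\qquad X(\omega\xi)=\omega^uX(\xi),
\]
according to Lemma~\ref{lem:character}. If $g$ is available and nowhere zero, and $j$ is a new coordinate, then $g^{x_j}$ is made available in the same way, by applying the lemma for each value of the arguments of $g$. A function that vanishes with probability $O(1/q)$ may be redefined to be $1$ at its zeros.

Now let $\phi$ be a permutation of $(\F_q^*)^J$ with available coordinates $\phi_i$. Introduce an invertible $U$ supported on $J$, with
\[
U^{-1}\xi_i^{x_j}U=\phi_i^{x_j}\qquad(i\in J).
\]
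Since $U$ does not involve $j$, it nearly intertwines two diagonal representations of $(\Z/m)^J$ on average. By Lemma~\ref{lem:center}, it is near a map
\begin{equation}\label{eq:twist}
[\xi]\otimes v\mapsto[\phi(\xi)]\otimes u(\xi)v,\qquad u(\xi)\in GL(L).
\end{equation}
We use two kinds of permutation, and remove the unknown factor $u$ in each case. Let $X$ be a table in one coordinate.

First let $\phi$ multiply $\xi_i$ by a nowhere zero available function $g$ of other coordinates. Let $E\in\Gamma^+$ multiply a new coordinate $\zeta$ by $\xi_i$. In $E^{-1}U^{-1}EU$ the factors $u$ cancel, and what remains multiplies $\zeta$ by $g$. So we can form $X(g\zeta)$. In particular, we impose
\begin{equation}\label{eq:additive}
X(\zeta)+X(\xi\zeta)=X((1+\xi)\zeta),
\end{equation}
which says that $X$ is additive on average.

Second, let $\phi(\zeta)=\zeta+1$, with $\phi(-1)=1$. Require its matrix $U$ to commute with $X(\zeta')$ for another coordinate $\zeta'$. Then $u(\zeta)$ nearly commutes with $X(\zeta')$ for independent uniform arguments. Suppose $g$ does not involve $\zeta$ and takes each value with probability $O(1/q)$. Then $(\zeta,g(\zeta+1))$ and $(g\zeta,g)$ have bounded densities, so
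\[
U^{-1}X(g\zeta)U-X(g\zeta)\approx_\eps X(g(\zeta+1))-X(g\zeta)\approx_\eps X(g).
\]
Thus we can form $X(g)$.

For each $y\in\F_q$, equation~\eqref{eq:additive} shows that $X(y+\xi)-X(\xi)$ nearly agrees for two independent values of $\xi$. So there is an $F(y)\in\End(L)$ that is near it on average. It follows that $F(y+y')\approx_\eps F(y)+F(y')$ for \emph{all} $y,y'$. For any available $g$ we can form $F(g)$, as $X(g+\xi)-X(\xi)$ with a new coordinate $\xi$.

\emph{Step 4: testing the algebra.}
Let $g_i=\xi_i^{m/|F_i^*|}$, which is uniform in $F_i^*$. With one more variable $Y$, of empty support, impose
\begin{gather*}
F(\xi^{q_0}-\xi+cg_3)=0,\qquad F(\theta g_1)F(\theta g_2)=F(\theta g_1g_2),\\
F(\theta)=1,\qquad F(\lambda')=\lambda,\qquad F(\nu')Y+YF(\nu')=1 .
\end{gather*}
By~\eqref{eq:kernel}, the first argument is nearly uniform in $\ker\pi$. Every element of a finite vector space is a sum of two uniformly distributed elements. By additivity, $F$ is therefore near zero on all of $\ker\pi$, and the product relation holds on all of $F_1\times F_2$. So $F$ descends to a map $f:\cA\to\End(L)$ satisfying the hypotheses of Theorem~\ref{thm:amplify}, where the last relation gives $\rk f(\nu)\ge1/2-O(\eps)$. Hence $\val(\cS)=O(\eps/t)$, with a constant independent of $t$. A large fixed $t$ gives~\eqref{eq:sound}.

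\emph{Step 5: the converse.}
Suppose $\cS$ has an assignment on $M_0$ with error $\eta$. Choose linear sections of the quotients $L_i$ and evaluate them. This gives an $\F_Q$-linear unital map $f:\cA\to\End(\F_q^T\otimes M_0)$ that is multiplicative up to rank $d^{O(1)}\eta$. Up to the same rank, $f(\nu)$ is the shift by $h$ blocks.

Take the standard representation with $L=R^T\otimes M_0$. Put $X(\zeta)=f(\pi(\zeta))$, let $Y$ be the reverse shift, give the scalar tables their intended values, and take $u=1$ in~\eqref{eq:twist}. After passing to a multiple, parts (b) of Lemmas~\ref{lem:succinct} and~\ref{lem:coarse} supply the remaining variables. The error is $d^{O(1)}\eta+O(1/q)$. Since $q\ge2^{d^3}$, this proves~\eqref{eq:complete} for large $d$.
\end{proof}

\section{Applications to Network Coding}\label{sec:networks}

In this section, we apply the compression recursively and then translate systems into networks.

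\begin{thm}\label{thm:systems}
There is an algorithm that converts any Turing machine into an integer $d_0$, larger than any prescribed constant, and a system $\cS$ with at most $d_0$ variables and relations, such that $\val(\cS)<2^{-d_0^2}$ if the machine halts and $\val(\cS)\ge2^{-d_0}$ if it does not.
\end{thm}

\begin{proof}
By Kleene's recursion theorem, we can construct a program $\Pi$ that has access to its own text. Put $d_0=2^{|\Pi|+C}$ for a large constant $C$. On input $d\ge d_0$, the program performs the first $\lfloor\log d\rfloor$ steps of a fixed interleaving of two processes. One is the given machine. The other computes $\Pi(d_0)$ and then searches for an assignment for it with error less than $2^{-d_0}$.
\begin{itemize}
\item If the machine is the first to finish, then $\Pi$ prints $\{x=1\}$, of value $0$.
\item If the search is the first to finish, then $\Pi$ prints $\{x=1,\ x+x=x\}$, of value at least $1/2$.
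\item If neither finishes, then $\Pi$ prints the system that Theorem~\ref{thm:compress} gives for $(d,\Pi)$.
\end{itemize}
For large $C$, this takes at most $d$ steps. Let $\cS=\Pi(d_0)$.

Suppose the search finishes first, and let $d_1\ge d_0$ be the least input on which $\Pi$ notices this. Then $\val(\cS)<2^{-d_0}$, and repeated use of~\eqref{eq:sound} gives $\val(\Pi(d_1))<2^{-d_1}$, which is false. So the search never finishes first.

If the machine does not halt, then the search never finishes, and so $\val(\cS)\ge2^{-d_0}$. If it halts, let $d_1\ge d_0$ be the least input on which $\Pi$ notices this. Then $\val(\Pi(d_1))=0$, and repeated use of~\eqref{eq:complete} gives $\val(\cS)<2^{-d_0^2}$.
\end{proof}

An \emph{index coding instance} $\cI$ has finitely many messages and receivers, and each message is demanded at least once. The receiver $(i\mid J)$ demands message $i$ and knows all messages outside $\{i\}\cup J$. The associated network sends all messages into one bottleneck edge, whose head feeds every receiver. Each receiver also has direct edges from the sources of the messages it knows. A $(k,n)$ linear solution amounts to $k$-dimensional subspaces $B_i\subseteq\F^n$ such that
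\begin{equation}\label{eq:index}
B_i\cap\sum_{j\in J}B_j=0\quad\text{for every receiver }(i\mid J).
\end{equation}
Let $\beta_\F(\cI)=\inf n/k$, the reciprocal of the linear capacity. The next lemma is a quantitative form of the von Staudt construction; compare~\cite{ESG,KY2}.

\begin{lem}\label{lem:index}
From a system $\cS$ with at most $d$ relations, one can construct $\cI$ such that, for every finite field $\F$ and an absolute constant $c>0$,
\[
3+c\val_\F(\cS)\le\beta_\F(\cI)\le3+d\val_\F(\cS).
\]
\end{lem}

\begin{proof}
Treat $1$ as a variable, write $x=1$ as $1\cdot1=x$, and add the relations $x\cdot1=x$ and $1\cdot x=x$. The messages are $e_1,e_2,e_3$ and, for each variable $x$, four messages $p_x,q_x,r_x,w_x$. The receivers are
\begin{gather*}
(e_3\mid e_1,e_2,p_x),\quad(e_1\mid e_2,e_3,q_x),\quad(e_2\mid e_1,e_3,r_x),\\
(e_2\mid p_1,e_3,w_x),\quad(e_3\mid r_x,e_2,w_x),\\
(p_x\mid e_2,e_3),\quad(r_x\mid e_2,e_3),\quad(w_x\mid e_2,e_3),\\
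(q_x\mid e_1,e_3),\quad(p_1\mid e_1,e_3),\quad(q_1\mid e_1,e_2),
\end{gather*}
together with $(e_3\mid p_y,q_x,r_z)$ for each relation $xy=z$, and $(e_3\mid w_x,q_y,r_z)$ for each relation $x+y=z$.

Given an assignment on $\F^k$ with error $\eta$, let the $e_i$ be the three coordinate blocks of $\F^{3k}$, and take the column spaces
\[
p_x=(1,x,0)^T,\quad q_x=(0,1,x)^T,\quad r_x=(1,0,-x)^T,\quad w_x=(1,1,-x)^T .
\]
Condition~\eqref{eq:index} can fail only at the receivers of the original relations, each time in dimension at most $\eta k$. Sending $d\eta k$ more symbols of $e_3$ repairs all failures.

Conversely, take a solution with $n=(3+\eta)k$. The $e_i$ are independent, and we project onto their sum. Up to dimension $O(\eta k)$, the displayed receivers force
\[
p_x=(1,P_x,0)^T,\quad q_x=(0,1,Q_x)^T,\quad r_x=(1,0,-R_x)^T,\quad w_x=(1,P_1,-R_x)^T,
\]
with $P_1$ and $Q_1$ invertible. Change bases so that $P_1=Q_1=1$. The other receivers give $Q_xP_y\approx_\eta R_z$ when $xy=z$, and $R_x+Q_y\approx_\eta R_z$ when $x+y=z$. The added relations give $P_x\approx_\eta Q_x\approx_\eta R_x$. So $(P_x)$ has error $O(\eta)$.
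\end{proof}

Following~\cite{BKL}, define the lexicographic product $\cI\bullet\cI'$. Its messages are the pairs $(i,i')$. For each pair of receivers $(i\mid J)$ and $(i'\mid J')$, it has a receiver that demands $(i,i')$ and lacks the messages in $\{i\}\times J'$ and all messages with first coordinate in $J$.

\begin{lem}\label{lem:product}
$\beta_\F(\cI\bullet\cI')=\beta_\F(\cI)\,\beta_\F(\cI')$.
\end{lem}

\begin{proof}
Tensor products of solutions give the upper bound. Given a $(k,n)$ solution of the product, let $C_i=\sum_{i'}B_{(i,i')}$. For each receiver $(i\mid J)$, the images of the $B_{(i,i')}$ modulo $\sum_{j\in J}C_j$ solve $\cI'$. So the image of $C_i$ has dimension at least $k'=\lceil\beta_\F(\cI')k\rceil$. Over a large extension field, generic $k'$-dimensional subspaces of the $C_i$ solve $\cI$. Thus $n\ge\beta_\F(\cI)k'$.
\end{proof}

\begin{thm}\label{thm:main}
For each prime $p$ there is an algorithm that, given a Turing machine and an integer $C\ge2$, outputs a network and a rational number $\gamma>0$ such that:
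\begin{enumerate}
\item[(a)] If the machine halts, then the linear capacity over every finite field of characteristic $p$ is at least $C\gamma$.
\item[(b)] If the machine does not halt, then the linear capacity over every finite field is at most $\gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\cS$ and $d_0$ from Theorem~\ref{thm:systems}, and add relations expressing $p\cdot1=0$. These do not change the value in characteristic $p$. In every other characteristic they bound it below by a positive constant depending only on $p$, which exceeds $2^{-d_0}$ when $d_0$ is large.

Apply Lemma~\ref{lem:index}. In case (a), $\beta_\F\le3+O(d_0)2^{-d_0^2}$ in characteristic $p$. In case (b), $\beta_\F\ge3+c2^{-d_0}$ over every finite field. For large $d_0$, the second bound divided by the first is a known rational number greater than $1$. By Lemma~\ref{lem:product}, a suitable lexicographic power makes this ratio at least $C$.
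\end{proof}

\begin{cor}\label{cor:capacity}
Let $\F$ be a finite field. No algorithm approximates the linear coding capacity over $\F$ of a given network within any constant factor. The same is true of the supremum of the linear coding capacities over all finite fields. In particular, neither can be computed to a requested additive accuracy.
\end{cor}

\begin{proof}
An approximation within a factor $C'$ separates the two cases of Theorem~\ref{thm:main} when $C>C'^2$. So does an approximation with additive error $\gamma/3$. Either would decide the halting problem.
\end{proof}

\begin{cor}\label{cor:cone}
Let $\F$ be a finite field, and consider any recursively enumerable family of linear rank inequalities over $\F$ with rational coefficients. For some number of variables, the region defined by the family is strictly larger than the closed cone generated by the rank vectors over $\F$.
\end{cor}

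\begin{proof}
For an index coding instance, consider the function of rank vectors
\[
\kappa=\min_i\Bigl(\dim B_i-\sum_{(i\mid J)}\dim\bigl(B_i\cap\textstyle\sum_{j\in J}B_j\bigr)\Bigr).
\]
It is concave and piecewise linear. Replacing each $B_i$ by a complement to the sum of its displayed intersections gives~\eqref{eq:index}. Rank vectors are closed under addition, so the linear capacity is the maximum of $\kappa$ on the section of the closed cone where the total span has dimension $1$.

Suppose the family defines this cone for every number of variables. Maximize $\kappa$ subject to that normalization, the Shannon inequalities, and longer and longer initial segments of the family. These linear programs have compact feasible regions, so their values decrease to the linear capacity. A search over codes approaches it from below. This computes the linear capacity to any accuracy, contrary to Corollary~\ref{cor:capacity}.
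\end{proof}

\end{document}
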